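# Perfect matching requires monotone circuits of size $2^{\Omega(n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the monotone circuit complexity of bipartite perfect matching on $n$ vertices is $2^{\Theta(n)}$. The lower bound holds for subgraphs of a fixed bounded-degree graph, so it is the first bound of the form $2^{\Omega(N)}$ for an explicit function of $N$ variables. We deduce an optimal separation: some monotone function has general circuits of size $O(N)$ but requires monotone circuits of size $2^{\Omega(N)}$. We also lift linear resolution width to dag-like communication with a gadget of constant size. All the circuit lower bounds hold for monotone real circuits. The main tool is a theorem on random projections of arbitrary sets.

## 1. Introduction

### Previous results

**Matching.** Razborov [Raz85] proved that bipartite perfect matching on $n$ vertices requires monotone circuits of size $n^{\Omega(\log n)}$. Cavalar, Göös, Riazanov, Sofronova and Sokolov [CGRSS26] improved this to $2^{n^{1/3-o(1)}}$, and Rao [Rao26] to $2^{\Omega(\sqrt n)}$. Dynamic programming gives the upper bound $2^{O(n)}$. The best bound for clique also has exponent about $\sqrt n$ [BM25, dRV25].

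**Arbitrary explicit functions.** In terms of the number $N$ of variables, a line of work including [AB87, And87, HR00] reached $2^{N^{1/2-o(1)}}$, due to Cavalar, Kumar and Rossman [CKR22]. For functions in P, Tardos [Tar88] gave the first exponential bound, and the best exponent is about $N^{1/3}$ (see [CFMSY26]). Proving $2^{\Omega(N)}$ for any function in NP is a long-standing problem, restated in [CGRSS26, CFMSY26]. For monotone *formulas*, the optimal bounds are known, both for matching [RW92] and for an explicit function [PR17].

**Lifting.** Garg, Göös, Kamath and Sokolov [GGKS20] lifted resolution width to monotone circuits and cutting planes. For linear width, their theorem and its refinements [LMMPZ22, dRV25] need gadgets of polynomial size.

### New results

A *monotone real circuit* has Boolean inputs and output, and its gates compute arbitrary nondecreasing real functions of at most two arguments. Monotone Boolean circuits are a special case. Size is the number of nodes.

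**Theorem 1.** There are constants $\Delta,\gamma>0$ and an explicit infinite family of bipartite graphs $\Gamma=(V,E)$ of maximum degree at most $\Delta$ with the following property. Suppose that a monotone real circuit accepts every perfect matching of $\Gamma$ and rejects every subgraph having a vertex cover of size at most $(\frac12-\gamma)|V|$. Then it has size $2^{\Omega(|V|)}=2^{\Omega(|E|)}$.

Consecutive graphs in the family differ in size by a bounded factor. Hence bipartite perfect matching on $n+n$ vertices has monotone circuit complexity $2^{\Theta(n)}$.

**Theorem 2.** There is an explicit monotone function of $N$ variables that has Boolean circuits of size $O(N)$ and depth $O(\log N)$, but requires monotone real circuits of size $2^{\Omega(N)}$. It is a polynomial threshold function of constant degree.

**Theorem 3.** For every $0<\delta\le1$ there is a constant $b$ such that the following holds, where $g$ is either the inner product on $b$ bits or the index function with $b$ positions. Let $F$ be an unsatisfiable CNF on $n$ variables, with clauses of width at most $\delta n/4$, that has no resolution refutation of width at most $\delta n$. Then every protocol for $F\circ g$ has size greater than $2^n$.

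Protocols are the triangle-dags defined in Section 2.

**Corollary 4.** (a) For some $k=\Theta(n)$, the $k$-clique function on $n$ vertices has monotone circuit complexity $2^{\Theta(n)}$.

(b) There are explicit unsatisfiable constant-width CNFs with $N$ variables and $O(N)$ clauses whose cutting planes refutations require $2^{\Omega(N)}$ lines.

The constants in these exponents are very small, and we do not optimise them.

### Outline

Sunflower arguments approximate each gate by a DNF of small width. We instead project the inputs so that each gate becomes *exactly* such a DNF.

Take $2^{O(n)}$ arbitrary sets of $n\times m$ arrays, where $m$ is a large constant. We show that one can delete a tiny fraction of all arrays so that, on keeping one random entry from each row, all the sets project to DNFs of width $\varepsilon n$. This is the projection theorem of Section 3. Section 4 rules out small protocols built from such DNFs, which proves Theorem 3. Section 5 carries out the projections inside the matching problem. Section 6 proves Theorem 2.

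## 2. Protocols

We write $\mu$ for the uniform probability measure on a finite set. All $L^2$ norms are taken with respect to this measure, and logarithms are to base 2.

For $\alpha\in X^I$ with $I\subseteq[n]$, the *subcube* $[\alpha]\subseteq X^n$ is the set of extensions of $\alpha$. Its *width* is $|I|$. A set is *$k$-narrow* if it is a possibly empty union of subcubes of width at most $k$.

A *constraint system* $F$ has variables $z_1,\dots,z_n$ over a finite alphabet $\Sigma$. Each constraint depends on a set of variables called its *scope*. A *$w$-strategy* for $F$ is a nonempty family $\mathcal H$ of partial assignments such that:

- no member assigns the whole scope of a constraint and violates it;
- $\mathcal H$ is closed under restriction;
- if $\rho\in\mathcal H$, $\operatorname{dom}\rho\subseteq J$ and $|J|\le w$, then $\rho$ has an extension in $\mathcal H$ with domain $J$.

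Atserias and Dalmau [AD08] proved that a CNF with clauses of width at most $w$ and no resolution refutation of width at most $w$ has a $w$-strategy.

A *gadget* $\mathcal G$ consists of finite sets $X$ (Alice's inputs) and $Y$ (Bob's inputs), together with subsets $Y(x,z)\subseteq Y$ for $x\in X$ and $z\in\Sigma$. A function $g:X\times Y\to\Sigma$ gives the gadget $Y(x,z)=\{y:g(x,y)=z\}$. For vectors $x,z$ we put $Y(x,z)=\prod_iY(x_i,z_i)$.

A *protocol* for $F\circ\mathcal G$ is a rooted directed acyclic graph of out-degree at most two. Each node $v$ carries functions $a_v:X^n\to\mathbb R$ and $b_v:Y^n\to\mathbb R$. A pair $(x,y)$ is *active* at $v$ if $a_v(x)>b_v(y)$. We require:

1. Every pair is active at the root.
2. A pair active at an internal node is active at one of its children.
3. Each leaf is labelled by a constraint. If $(x,y)$ is active at the leaf and $y\in Y(x,z)$, then $z$ violates that constraint.

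The size is the number of nodes. This is the triangle-dag model of [Sok17, HP18, GGKS20], and it includes rectangle-dags.

The *columns* of $v$ are the sets $A_v(y)=\{x:a_v(x)>b_v(y)\}$. For fixed $v$ they are nested. A protocol is *$k$-narrow* if all its columns are $k$-narrow.

**Lemma 5 (transfer).** Let $(a_v,b_v)$ be a protocol for $F\circ\mathcal G^+$. Suppose we are given nonempty sets $\operatorname{Lift}(x)\subseteq(X^+)^n$ for $x\in X^n$, and a map $\beta:Y^n\to(Y^+)^n$, such that
$$y\in Y(x,z)\ \text{ and }\ x^+\in\operatorname{Lift}(x)\quad\Longrightarrow\quad\beta(y)\in Y^+(x^+,z).$$
Then $a'_v(x)=\max_{x^+\in\operatorname{Lift}(x)}a_v(x^+)$ and $b'_v=b_v\circ\beta$ define a protocol for $F\circ\mathcal G$ on the same graph.

*Proof.* The pair $(x,y)$ is active at $v$ exactly when $(x^+,\beta(y))$ is active at $v$ for some $x^+\in\operatorname{Lift}(x)$. All three conditions follow. ∎

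## 3. The projection theorem

### 3.1 Most points have short certificates

Call a gadget *regular* if all sets $Y(x,z)$ are nonempty and, for each $z\in\Sigma$, choosing $x\in X$ uniformly and then $y\in Y(x,z)$ uniformly gives a uniform $y\in Y$. In that case
$$P_zh(x)=\mathop{\mathbb E}_{y\in Y(x,z)}h(y)$$
defines an operator $L^2(Y)\to L^2(X)$ of norm at most 1.

Let $\mathbb V$ be a totally ordered set. For $f:Y^n\to\mathbb V$ and $x\in X^n$, define
$$f^x(z)=\max_{y\in Y(x,z)}f(y).$$
For a function $\varphi:Y\to\mathbb V$ of one coordinate, call $(x,y)\in X\times Y$ *stuck for $\varphi$* if $\varphi(y)>\min_{z\in\Sigma}\varphi^x(z)$. Put
$$P_z^\varphi h(x)=\mathop{\mathbb E}_{y\in Y(x,z)}\big[\mathbf 1[(x,y)\text{ is stuck for }\varphi]\,h(y)\big].$$

The next proof processes one coordinate at a time, as in the inductive proof of the Sauer–Shelah lemma. Related shattering statements for random projections appear in [GRSS23, Kor26].

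**Lemma 6.** Suppose that the gadget is regular and that $\|P_z^\varphi\|\le\lambda\le1$ for all $z\in\Sigma$ and all $\varphi:Y\to\mathbb V$. Fix $f:Y^n\to\mathbb V$, $z\in\Sigma^n$ and $k\ge0$. Choose $x\in X^n$ uniformly and then $y\in Y(x,z)$ uniformly. With probability at least $1-2^n\lambda^k$, there is a subcube of width at most $k$, containing $z$, on which $f^x\ge f(y)$.

*Proof.* For each $S\subseteq[n]$ we define functions $f_i^S$ on $X^i\times Y^{n-i}$, starting with $f_0^S=f$. Given $x_{<i}$ and $y_{>i}$, let $\varphi=f_{i-1}^S(x_{<i},\,\cdot\,,y_{>i})$, and set
$$f_i^S(x_{\le i},y_{>i})=\begin{cases}\varphi^{x_i}(z_i)&\text{if }i\in S,\\ \min_{\zeta\in\Sigma}\varphi^{x_i}(\zeta)&\text{if }i\notin S.\end{cases}$$
Let $\chi_i^S(x_{\le i},y_{\ge i})$ be the indicator that $(x_i,y_i)$ is stuck for this $\varphi$.

If $z'$ agrees with $z$ on $S$, we may bound each minimum by its term $\zeta=z'_i$. This gives
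$$f_n^S(x)\le f^x(z').\tag{1}$$

The function $\chi_i^S$ depends on $S$ only through $S\cap[i-1]$. So for each $(x,y)$ there is a unique set $S=S(x,y)$ such that $i\in S$ if and only if $\chi_i^S=1$. For this set, $f_i^S(x_{\le i},y_{>i})$ is nondecreasing in $i$. At a step $i\in S$ this holds because $y_i\in Y(x_i,z_i)$. At any other step it holds because the pair is not stuck. Hence $f_n^S(x)\ge f(y)$. By (1), it remains to bound the probability that $|S(x,y)|>k$.

Fix a set $S$. Define functions $h_i$ on $X^i\times Y^{n-i}$ by $h_0=1$ and
$$h_i(x_{\le i},y_{>i})=\mathop{\mathbb E}_{y_i\in Y(x_i,z_i)}\big[\psi_i\cdot h_{i-1}(x_{<i},y_{\ge i})\big],$$
where $\psi_i=\chi_i^S$ for $i\in S$ and $\psi_i=1$ otherwise. Since $\psi_i$ does not depend on $y_{<i}$,
$$h_n(x)=\mathop{\mathbb E}_{y\in Y(x,z)}\prod_{i\in S}\chi_i^S.$$

For each fixed $(x_{<i},y_{>i})$, the step from $h_{i-1}$ to $h_i$ applies an operator $P_{z_i}^\varphi$ if $i\in S$, and applies $P_{z_i}$ otherwise. So $\|h_i\|\le\lambda\|h_{i-1}\|$ in the first case, and $\|h_i\|\le\|h_{i-1}\|$ in the second. Therefore
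$$\Pr[S(x,y)=S]\le\mathbb E\,h_n\le\|h_n\|\le\lambda^{|S|}.$$
Sum over the sets $S$ of size greater than $k$. ∎

The *index gadget* over an alphabet $\Xi$ has $X=[m]$, $Y=\Xi^m$ and $Y(p,\xi)=\{y:y_p=\xi\}$. It is regular.

**Lemma 7.** For the index gadget and every $\varphi$ and $\xi$, we have $\|P_\xi^\varphi\|^2\le|\Xi|^3/m$.

*Proof.* Let $E_p=\{y:\varphi(y)>\min_\zeta\varphi^p(\zeta)\}$, and let $\zeta_p$ attain the minimum. No $y\in E_p$ has $y_p=\zeta_p$. The sets $E_p$ are nested, so renumber the positions to get $E_1\supseteq\dots\supseteq E_m$. Then $E_p$ omits a value at each of the first $p$ positions. Thus
$$\sum_p\mu(E_p)\le\sum_{p\ge1}(1-1/|\Xi|)^p\le|\Xi|.$$
By Cauchy–Schwarz,
$$|P_\xi^\varphi h(p)|\le|\Xi|\cdot\mathbb E[\mathbf 1_{E_p}|h|]\le|\Xi|\,\mu(E_p)^{1/2}\|h\|.$$
Square and average over $p$. ∎

### 3.2 Thin caps can be deleted

Lemma 6 says little about a projected point with very few preimages. The next lemma will let us delete such preimages. Its proof adapts the mild random restrictions that Lovett, Wu and Zhang [LWZ21] use to compress decision lists.

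We use Shearer's inequality [CGFS86]: if $Z\subseteq\Xi^J$ is nonempty, $R\subseteq J$ is uniformly random, and $Z_R$ is the projection of $Z$ to $R$, then $\mathbb E\log|Z_R|\ge\frac12\log|Z|$. By Jensen's inequality,
$$\mathbb E\,\mu(Z_R)\ge\mu(Z)^{1/2}.\tag{2}$$

Let $f:\Xi^J\to\mathbb R\cup\{-\infty\}$. A *$\theta$-thin cap* of $f$ is a set of the form $\{u\in C:f(u)>t\}$ whose measure is at most $\theta\mu(C)$, where $C$ is a subcube of width $n$ and $t\in\mathbb R$.

**Lemma 8.** The union of all $\theta$-thin caps of $f$ has measure at most $2^n\sqrt\theta$.

*Proof.* List the finitely many thin caps, with subcubes $C_1,C_2,\dots$ and thresholds $t_1\le t_2\le\cdots$. Let $Z_j$ be the part of the $j$th cap that lies in no earlier cap. Write $\mu(Z_j)=\theta_j\mu(C_j)$, so that $\theta_j\le\theta$.

For $l<j$ we have $Z_j\cap C_l=\emptyset$. Indeed, a point in this intersection has $f>t_j\ge t_l$, and so lies in the $l$th cap.

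Let $I_j$ be the set of coordinates fixed by $C_j$. It follows that, for every $R\subseteq J$, the projections $(Z_j)_R$ with $I_j\subseteq R$ are pairwise disjoint. Their measures therefore sum to at most 1.

Now choose $R$ uniformly. The event $I_j\subseteq R$ has probability $2^{-n}$. Conditioning on it and applying (2) to the free coordinates of $C_j$, we get
$$\sum_j2^{-n}\mu(C_j)\sqrt{\theta_j}\le1.$$
Hence $\sum_j\mu(C_j)\theta_j\le2^n\sqrt\theta$. ∎

### 3.3 Exact projections

For $u\in(\Xi^m)^n$ and $q\in[m]^n$, write $u[q]=(u_{1,q_1},\dots,u_{n,q_n})\in\Xi^n$. For a set $Z$ of arrays, write $Z[q]=\{u[q]:u\in Z\}$.

**Theorem 9 (projection theorem).** For every finite alphabet $\Xi$, every $\varepsilon>0$ and every $K\ge2$, there is $m=m(\Xi,\varepsilon,K)$ such that the following holds for all $n\ge1$. Suppose we are given at most $K^n$ pairs of functions
$$f_j:(\Xi^m)^n\to\mathbb R\cup\{-\infty\},\qquad t_j:[m]^n\to\mathbb R.$$
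Then there is a set $Z\subseteq(\Xi^m)^n$ such that:

1. $Z[q]=\Xi^n$ for every $q$.
2. For all but a $K^{-n}$ fraction of $q$, all the sets $\{u\in Z:f_j(u)>t_j(q)\}[q]$ are $\varepsilon n$-narrow.

*Proof.* By increasing $K$, assume $K\ge|\Xi|$. Put $Q=K^n$ and $m=\lceil|\Xi|^3K^{46/\varepsilon}\rceil$. By Lemma 7, Lemma 6 applies to the index gadget with $\lambda^{\varepsilon n}=Q^{-23}$.

Start with $Z=(\Xi^m)^n$. For $\xi\in\Xi^n$, let $C(\xi,q)=\{u:u[q]=\xi\}$, which is a subcube of width $n$ in $\Xi^{mn}$. For the current $Z$, put
$$Z(j,\xi,q)=\{u\in Z\cap C(\xi,q):f_j(u)>t_j(q)\}.$$
Call this set *thin* if it is nonempty and has density at most $Q^{-18}$ in $C(\xi,q)$. Let $f_j^Z$ equal $f_j$ on $Z$ and $-\infty$ elsewhere.

Repeat the following while possible. Choose $(j,\xi)$ such that $Z(j,\xi,q)$ is thin for more than a $Q^{-4}$ fraction of $q$, and delete all these thin sets from $Z$.

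By Lemma 8 applied to $f_j^Z$, one round deletes measure at most $2^nQ^{-9}\le Q^{-8}$. A deleted set stays empty, so each of the at most $Q^2$ pairs $(j,\xi)$ is chosen at most $Q^4$ times. The total measure deleted is therefore at most $Q^{-2}<|\Xi|^{-n}$. So the final $Z$ meets every $C(\xi,q)$, which proves part 1.

Fix $(j,\xi)$. Call $q$ *bad* for $(j,\xi)$ if $\xi$ belongs to $\{u\in Z:f_j(u)>t_j(q)\}[q]$ but lies in no subcube of width at most $\varepsilon n$ contained in that set.

For a bad $q$, the set $Z(j,\xi,q)$ is nonempty. For each $u$ in it, the pair $(q,u)$ fails the conclusion of Lemma 6 for the function $f_j^Z$ and the point $\xi$. Indeed, a subcube on which $(f_j^Z)^q\ge f_j(u)>t_j(q)$ would be contained in the projected set.

Consequently the bad $q$ for which $Z(j,\xi,q)$ is not thin have measure at most $Q^{18}\cdot2^nQ^{-23}\le Q^{-4}$. Those for which it is thin have measure at most $Q^{-4}$, because the deletion process has stopped. Summing over $(j,\xi)$ gives at most $2Q^{-2}\le Q^{-1}$. ∎

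The loss $2^n$ in Lemma 8 does not depend on $m$, whereas the gain in Lemma 7 grows with $m$. This is why a constant $m$ suffices.

## 4. Narrow protocols and lifting

Call a gadget *$\lambda$-mixing* if it is regular and $\|P_z^\varphi\|\le\lambda$ for all $z\in\Sigma$ and all $\varphi:Y\to\{0,1\}$. Call it *symmetric* if for all $x\in X$ and $z,z'\in\Sigma$ there is $x'\in X$ with $Y(x',z')=Y(x,z)$.

**Proposition 10.** Let $0<\delta\le1$. Suppose that $F$ has a $\delta n$-strategy and scopes of size at most $\delta n/4$. Let $\mathcal G$ be symmetric and $2^{-20/\delta}$-mixing, and put
$$\varepsilon=\min\{\delta/4,\ 1/\log(|X||\Sigma|)\}.$$
Then $F\circ\mathcal G$ has no $\varepsilon n$-narrow protocol of size at most $2^n$.

*Proof.* Suppose there is such a protocol, and let $\mathcal H$ be the strategy. Consider triples $(v,\alpha,\rho)$ in which $v$ is a node, $\alpha\in X^I$, and $\rho\in\mathcal H$ has domain $I$, where $|I|\le\varepsilon n$. There are at most $8^n$ triples. Starting with $Y^*=Y^n$, define
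$$B(v,\alpha,\rho)=\{y\in Y^*:[\alpha]\subseteq A_v(y)\text{ and }y_I\in Y(\alpha,\rho)\}.$$

As long as one of these sets is nonempty and has measure less than $8^{-n}$ in $Y^n$, delete it from $Y^*$. Each triple is used at most once, so $Y^*$ remains nonempty.

Call a node *alive* if one of its triples has a nonempty set at the end. The root is alive, with $I=\emptyset$. We show that an alive node is not a leaf and has an alive child. This is impossible in a finite acyclic graph.

Let $B=B(v,\alpha,\rho)$ be nonempty. Its projection $B'$ to the coordinates outside $I$ has measure at least $8^{-n}$. Apply Lemma 6 on those coordinates, with $f=\mathbf 1_{B'}$, an arbitrary point $z^0$, and $k=\delta n/4$. The failure probability is at most $2^n2^{-5n}<8^{-n}$, while the sampled $y$ is uniform. So some successful outcome has $y\in B'$. This gives $p\in X^{[n]\setminus I}$ and $S\subseteq[n]\setminus I$, with $|S|\le\delta n/4$, such that $B'$ meets $Y(p,z')$ whenever $z'_S=z^0_S$.

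Extend $\rho$ to $\rho'\in\mathcal H$ with domain $I\cup S$. Define $x\in X^n$ as follows:

- on $I$, it equals $\alpha$;
- for $i\in S$, use symmetry to choose $x_i$ with $Y(x_i,\rho'_i)=Y(p_i,z_i^0)$;
- elsewhere, it equals $p$.

Then
$$B\cap Y(x,z)\ne\emptyset\quad\text{for every }z\in\Sigma^n\text{ extending }\rho'.\tag{3}$$
Also, $(x,y)$ is active at $v$ for every $y\in B$, because $x\in[\alpha]$.

Suppose that $v$ is a leaf. Extend $\rho'$ within $\mathcal H$ to include the scope of its constraint, and then arbitrarily to a full assignment $z$. This $z$ satisfies the constraint, so (3) contradicts the leaf condition.

So $v$ is internal. For each child $v_j$, if some column of $v_j$ contains $x$, take the smallest such column. Choose a subcube $[\alpha_j]\ni x$ inside it, with domain $I_j$ of size at most $\varepsilon n$. If no column of $v_j$ contains $x$, put $I_j=\emptyset$.

The set $I\cup S\cup\bigcup_jI_j$ has size at most $\delta n$. Extend $\rho'$ to it within $\mathcal H$, and then arbitrarily to a full assignment $z$. By (3), choose $y\in B\cap Y(x,z)$. The pair $(x,y)$ is active at some child $v_j$. Since columns are nested, $[\alpha_j]\subseteq A_{v_j}(y)$. Hence $y\in B(v_j,\alpha_j,z_{I_j})$, and $v_j$ is alive. ∎

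**Proof of Theorem 3.** Let $X_0=[m_0]\times\{0,1\}$, $Y_0=\{0,1\}^{m_0}$ and $g_0((p,e),y)=y_p\oplus e$. This gadget is symmetric. For each fixed $e$ it is an index gadget, so by Lemma 7 it is $2^{-20/\delta}$-mixing for a large constant $m_0$. Let $\varepsilon$ be as in Proposition 10, and let $m=m(X_0,\varepsilon,2|Y_0|)$. Define
$$g_1:X_0^m\times([m]\times Y_0)\to\{0,1\},\qquad g_1(u,(j,y))=g_0(u_j,y).$$

Suppose that $F\circ g_1$ has a protocol of size at most $2^n$. Apply Theorem 9 with $f_{v,y}=a_v$ and $t_{v,y}(q)=b_v(q,y)$, indexed by nodes $v$ and by $y\in Y_0^n$. Take the resulting set $Z$ and a $q$ satisfying part 2. Lemma 5, with
$$\operatorname{Lift}(x)=\{u\in Z:u[q]=x\},\qquad\beta(y)=(q,y),$$
gives an $\varepsilon n$-narrow protocol for $F\circ g_0$ of the same size. This contradicts Proposition 10.

Finally, every function $h:X\times Y\to\{0,1\}$ is a subfunction of both index and inner product with $b=|X|$. Give Bob the string $h(\cdot,y)$, and give Alice the position $x$ or its unit vector. Apply this to $g_1$. ∎

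**Proof of Corollary 4(b).** Tseitin formulas on constant-degree expanders have constant width and $O(n)$ clauses, and they require resolution width $\Omega(n)$ [BW01]. Substitute an inner product on $b$ bits for each variable, and expand each clause into a constant-size CNF.

A cutting planes line $\ell_1(x)+\ell_2(y)\ge t$ is false exactly when $t-\ell_1(x)>\ell_2(y)$. A false conclusion has a false premise. So a refutation of the substituted formula is a protocol of the same size, and Theorem 3 applies. ∎

## 5. Matching

### 5.1 An orientation principle

Put $\kappa=41$, $d=10\kappa$ and $c=4\kappa$. For the prime $409=d-1$, Lubotzky, Phillips and Sarnak [LPS88] construct simple $d$-regular bipartite graphs $H$ whose nontrivial eigenvalues have absolute value at most $2\sqrt{409}<\kappa$. Consecutive graphs in this family differ in size by a bounded factor.

Let $H$ have vertex set $[n]$. By the expander mixing lemma, a set $S$ with $|S|\le n/10$ spans at most
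$$\frac{d|S|^2}{2n}+\frac{\kappa|S|}{2}\le\kappa|S|\tag{4}$$
edges.

Number the edges at each vertex by $[d]$. The system $F_H$ has a variable $z_i\in\Sigma=\binom{[d]}c$ for each vertex $i$, describing the $c$ incident edges that $i$ *chooses*. For each edge there is a constraint saying that exactly one endpoint chooses it. The system is unsatisfiable because $c<d/2$.

**Lemma 11.** $F_H$ has an $(n/20)$-strategy.

*Proof.* We use the standard closure argument for expanders (see [AR01]). Call $S$ *closed* if every vertex outside $S$ has at most $2\kappa$ neighbours in $S$. An intersection of closed sets is closed, so each $I$ has a smallest closed superset $\operatorname{cl}(I)$. It is obtained by repeatedly adding a vertex with more than $2\kappa$ neighbours in the current set.

If $|I|\le n/20$, then $|\operatorname{cl}(I)|\le2|I|$. Otherwise, after $|I|$ additions we would have $2|I|$ vertices spanning more than $2\kappa|I|$ edges, contrary to (4).

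Let $\mathcal H$ consist of the assignments to sets $I$ of size at most $n/20$ that extend to $\operatorname{cl}(I)$ without violating a constraint. Only the extension property needs proof.

Let $I\subseteq J$ with $|J|\le n/20$, and take a valid assignment on $\operatorname{cl}(I)$. By (4), every nonempty subset of $\operatorname{cl}(J)$ induces a graph with a vertex of degree at most $2\kappa$. So we can order $\operatorname{cl}(J)\setminus\operatorname{cl}(I)$ so that each vertex has at most $2\kappa$ earlier neighbours in the order. Each also has at most $2\kappa$ neighbours in $\operatorname{cl}(I)$.

Assign the vertices in this order. At each vertex, at most $4\kappa=c$ edges have their status forced, and at least $6\kappa\ge c$ are free. So it can choose exactly $c$ edges consistently. ∎

### 5.2 From circuits to protocols

A *port gadget* has finite sets $L,R$ with $|R|=|L|+d$. Each Alice input $x$ specifies a bijection $x:[d]\sqcup L\to R$. The vertices $x(1),\dots,x(d)$ are its *ports*. Each Bob input is a pair $(T,U)$ with $T\subseteq L$, $U\subseteq R$ and $|U|=|T|+c$. We put
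$$Y(x,z)=\{(T,U)\in Y:x(z\cup T)=U\}.$$

**Proposition 12.** There is a port gadget $\mathcal G$, independent of $H$, such that every protocol for $F_H\circ\mathcal G$ has size greater than $2^n$.

We prove this in Sections 5.3–5.5. First we deduce Theorem 1.

**Proof of Theorem 1.** The graph $\Gamma$ has copies $L^i,R^i$ of $L,R$ for each $i\in[n]$. Join $L^i$ completely to $R^i$. For each edge $ii'$ of $H$, join $R^i$ completely to $R^{i'}$. Since $H$ is bipartite and regular, $\Gamma$ is bipartite with equal sides. It has bounded degree, and $|V|=n(2|L|+d)$.

An input $x\in X^n$ gives a perfect matching $M_x$. Match each $l\in L^i$ to $x_i(l)\in R^i$. For each edge $ii'$ of $H$, numbered $s$ at $i$ and $s'$ at $i'$, match $x_i(s)$ to $x_{i'}(s')$.

An input $y=((T_i,U_i))_i$ gives the vertex set
$$C_y=\bigcup_i\big((L^i\setminus T_i)\cup U_i\big).$$
Its size is $n(|L|+c)=(\frac12-\gamma)|V|$, where $\gamma=(d/2-c)/(2|L|+d)>0$. Let $G_y$ consist of the edges of $\Gamma$ with exactly one endpoint in $C_y$. Then $C_y$ is a vertex cover of $G_y$.

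Take a monotone real circuit that accepts every $M_x$ and rejects every $G_y$. Let $a_v(x)$ and $b_v(y)$ be the values of its node $v$ on $M_x$ and $G_y$. Every pair is active at the output. By monotonicity, a pair active at a gate is active at one of the gate's inputs.

To check the leaf condition, suppose $y\in Y(x,z)$. For $l\in L^i$ we have $l\in T_i$ if and only if $x_i(l)\in U_i$. So every edge of $M_x$ between $L^i$ and $R^i$ belongs to $G_y$. A port $x_i(s)$ lies in $C_y$ if and only if $s\in z_i$. So if an edge between $R^i$ and $R^{i'}$ lies in $M_x\setminus G_y$, then $z$ violates the constraint for $ii'$. Label the variables of such edges by that constraint, and label all other leaves arbitrarily.

This is a protocol, so the circuit has size greater than $2^n=2^{\Omega(|V|)}$.

For the last assertion of the theorem, restrict the matching function to a largest $\Gamma$ that fits, together with a fixed perfect matching on the remaining vertices. The upper bound $O(n2^n)$ for $n+n$ vertices is the usual dynamic program over subsets of one side. ∎

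**Proof of Corollary 4(a).** Form a graph whose vertices are the edges of $\Gamma$ and one extra vertex. Join two edges of $\Gamma$ when they are disjoint. Join the extra vertex to $e$ when $e$ is present in the input. This graph has $O(|V|)$ vertices. It has a clique of size $|V|/2+1$ exactly when the input has a perfect matching. Pad with isolated vertices to obtain all sizes. The obvious DNF gives the upper bound. ∎

### 5.3 A mixing port gadget

Let $\mathcal G_0$ be the port gadget with $|L_0|=r^3$ and $|R_0|=r^3+d$, defined as follows. Write $D=[d]\sqcup L_0$. The set $X_0$ consists of all bijections $D\to R_0$, and $Y_0$ consists of all pairs $(T,U)$ with $|T|=r$ and $|U|=r+c$. This gadget is regular. It is also symmetric, since Alice can permute her ports.

**Lemma 13.** For every $\lambda>0$, the gadget $\mathcal G_0$ is $\lambda$-mixing when $r$ is sufficiently large.

*Proof.* Let $\Pi$ send a function to the constant function equal to its mean. We first show that $\|P_z-\Pi\|=o(1)$ as $r\to\infty$. By regularity,
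$$\|P_z-\Pi\|^4=\|(P_z^*P_z)^2-\Pi\|.$$

Call $(T,U)$ and $(T'',U'')$ *disjoint* if $T\cap T''=U\cap U''=\emptyset$. The group $\operatorname{Sym}(L_0)\times\operatorname{Sym}(R_0)$ is transitive on $Y_0$ and on ordered disjoint pairs. Every invariant Markov operator on $Y_0$ is therefore doubly stochastic and has norm at most 1. Let $N_0$ be the operator that moves to a uniformly random disjoint element.

An invariant Markov operator $N$ that moves to a disjoint element with probability $1-\eta$ equals $(1-\eta)N_0+\eta N'$ for some invariant Markov operator $N'$. Hence $\|N-N_0\|\le2\eta$.

For $N=\Pi$ we have $\eta=O(1/r)$. The operator $(P_z^*P_z)^2$ describes a walk
$$(T,U),\quad x,\quad(T',U'),\quad x',\quad(T'',U'').$$
Given the middle pair, $x$ and $x'$ are independent uniform bijections taking $z\cup T'$ to $U'$. The sets $T,T''$ are further independent uniform $r$-sets, and $U=x(z\cup T)$ and $U''=x'(z\cup T'')$.

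With probability $1-O(1/r)$, the sets $T,T',T''$ are pairwise disjoint. In that case $x(z),x'(z)$ are independent uniform $c$-subsets of $U'$, and $x(T),x'(T'')$ are independent uniform $r$-subsets of $R_0\setminus U'$. So $U\cap U''=\emptyset$ with probability $1-O(1/r)$. Both operators are thus within $o(1)$ of $N_0$, and $\|P_z-\Pi\|=o(1)$ follows.

Now let $\varphi$ be Boolean. A pair $(x,y)$ is stuck exactly when $\varphi(y)=1$ and $\varphi$ vanishes on some $Y_0(x,z')$. So for each $x$, the value $P_z^\varphi h(x)$ is either $0$ or $(P_z-P_{z'})(\varphi h)(x)$ for some $z'$. Therefore
$$\|P_z^\varphi\|^2\le\sum_{z'\in\Sigma}\|P_z-P_{z'}\|^2=o(1),$$
uniformly in $\varphi$. ∎

Fix $r$ so that $\mathcal G_0$ is $2^{-400}$-mixing. The scopes of $F_H$ have size $2\le n/80$, since $n\ge2d$. Lemma 11 and Proposition 10, with $\delta=1/20$, give a constant $\varepsilon>0$ such that
$$F_H\circ\mathcal G_0\text{ has no }\varepsilon n\text{-narrow protocol of size at most }2^n.\tag{5}$$

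### 5.4 Two larger port gadgets

To use Theorem 9, we want Alice to hold a string of $\mathcal G_0$-inputs, of which Bob selects one. In $\mathcal G_1$ she encodes the string in the locations of her ports. The selection works provided that an auxiliary matching suits Bob's choice. The gadget $\mathcal G_2$ allows a preliminary projection that makes the auxiliary matching free in most coordinates.

In both gadgets, Bob's inputs are all pairs $(T,U)$ with $|U|=|T|+c$.

**The gadget $\mathcal G_1$.** Put
$$m_1=m(X_0,\varepsilon,8|Y_0|),\qquad\Omega=X_0^{m_1},\qquad\Lambda=R_0\times[|\Omega|-1].$$
Let $L_1=L_0\sqcup\Lambda$ and $R_1=D\times\Omega$. Thus $[d]\sqcup L_1=D\sqcup\Lambda$ has the same size as $R_1$.

An Alice input is a pair $(\omega,\tau)$, where $\omega\in\Omega$ and $\tau:\Lambda\to D\times(\Omega\setminus\{\omega\})$ is a bijection. It specifies the bijection $x_{\omega,\tau}$ that sends $s\in D$ to $(s,\omega)$ and acts as $\tau$ on $\Lambda$. The number of choices of $\tau$ does not depend on $\omega$. We index them by a fixed set $\Theta$, so that $X_1=\Omega\times\Theta$.

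For $j\in[m_1]$, colour $(s,\omega')\in R_1$ with $\omega'_j(s)\in R_0$, and colour each element of $\Lambda$ with its first coordinate. Each set $D\times\{\omega'\}$ contains every colour exactly once. Call $(\omega,\tau)$ *$j$-suitable* if $\tau$ preserves colours. For every $\omega$ and $j$ there is such a $\tau$, because its domain and range each contain every colour $|\Omega|-1$ times.

For $(T,U)\in Y_0$, let $\Lambda_U$ and $R_{1,U}$ be the parts of $\Lambda$ and $R_1$ with colours in $U$. Define
$$\beta_j(T,U)=(T\cup\Lambda_U,\ R_{1,U}).$$
This lies in $Y_1$, since $|R_{1,U}|-|\Lambda_U|=|U|$. We have
$$(\omega,\tau)\text{ is }j\text{-suitable and }y\in Y_0(\omega_j,z)\quad\Longrightarrow\quad\beta_j(y)\in Y_1((\omega,\tau),z).\tag{6}$$
Indeed, if $\omega_j(z\cup T)=U$, then $x_{\omega,\tau}$ maps $z\cup T$ onto $R_{1,U}\cap(D\times\{\omega\})$, and it maps $\Lambda_U$ onto the rest of $R_{1,U}$.

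**The gadget $\mathcal G_2$.** Put
$$\varepsilon'=1/\log|X_1|,\qquad m_2=m(\Theta,\varepsilon',2|Y_1||\Omega|).$$
Let $R_2=D\times\Omega^{m_2}$ and $L_2=L_0\sqcup(\Lambda\times[m_2])\sqcup L'$, where the padding set $L'$ makes $|R_2|=|L_2|+d$. This is possible because $|\Omega|^{m_2}\ge1+m_2(|\Omega|-1)$.

For $j\in[m_2]$ and $w\in\Omega^{m_2}$, define two injections:

- $e_j:D\sqcup\Lambda\to[d]\sqcup L_2$ is the identity on $D$ and sends $l\in\Lambda$ to $(l,j)$.
- $\iota_{w,j}:R_1\to R_2$ sends $(s,\omega')$ to $(s,w')$, where $w'$ is $w$ with its $j$th entry replaced by $\omega'$.

An Alice input is a pair $(w,u)\in\Omega^{m_2}\times\Theta^{m_2}$. Its bijection $x$ is defined outside $L'$ by
$$x\circ e_j=\iota_{w,j}\circ x_{w_j,u_j}\qquad\text{for all }j\in[m_2].$$
These equations agree on $D$, where they give $x(s)=(s,w)$. They send $\Lambda\times\{j\}$ to points $(s,w')$ with $w'$ differing from $w$ exactly in entry $j$. So they define an injection. Extend it to $L'$ in any fixed way that gives a bijection.

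For $(T,U)\in Y_1$, put $\beta'_{w,j}(T,U)=(e_j(T),\iota_{w,j}(U))\in Y_2$. By the defining equations,
$$y\in Y_1((w_j,u_j),z)\quad\Longrightarrow\quad\beta'_{w,j}(y)\in Y_2((w,u),z).\tag{7}$$
Note that $\beta'_{w,j}$ does not depend on the entry $w_j$.

All these sets are independent of $n$.

### 5.5 Proof of Proposition 12

Suppose that $F_H\circ\mathcal G_2$ has a protocol $(a_v,b_v)$ of size at most $2^n$. We will contradict (5). From now on, $w,u,\omega,\tau$ denote $n$-tuples of the objects above, and the maps $\beta,\beta'$ act coordinatewise.

**Step 1: project the auxiliary matchings.** For each fixed $w\in(\Omega^{m_2})^n$, apply Theorem 9 over the alphabet $\Theta$ to the pairs
$$f_{v,y}(u)=a_v(w,u),\qquad t_{v,y}(q)=b_v(\beta'_{w,q}(y)),$$
indexed by nodes $v$ and by $y\in Y_1^n$. Let $Z_w$ be the resulting set. Call $(w,q)$ *good* if all the projected sets for $w$ are $\varepsilon'n$-narrow at $q$. By the choice of $m_2$, the fraction of pairs $(w,q)$ that are not good is less than $|\Omega|^{-n}$.

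Partition the pairs $(w,q)$ into classes by fixing $q$ and all entries of $w$ except those in $w[q]$. Each class has $|\Omega|^n$ members, so some class consists entirely of good pairs. Write it as $\{(w^\omega,q):\omega\in\Omega^n\}$, where $w^\omega[q]=\omega$. The map $\beta'_{w^\omega,q}$ is the same for every $\omega$.

By (7), we may apply Lemma 5 with this map and
$$\operatorname{Lift}(\omega,\tau)=\{(w^\omega,u):u\in Z_{w^\omega},\ u[q]=\tau\}.$$
We obtain a protocol $(a'_v,b'_v)$ for $F_H\circ\mathcal G_1$ such that, for all $v$, all $y\in Y_1^n$ and all $\omega\in\Omega^n$,
$$\{\tau\in\Theta^n:a'_v(\omega,\tau)>b'_v(y)\}\quad\text{is }\varepsilon'n\text{-narrow}.\tag{8}$$

**Step 2: project the ports.** Consider a node $v$, an input $y\in Y_0^n$, and a partial assignment $\alpha=(\omega^0,\tau^0)\in X_1^I$ with $|I|\le\varepsilon'n$. Define a function on $\Omega^n=(X_0^{m_1})^n$ by
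$$f_{v,y,\alpha}(\omega)=\begin{cases}\min\{a'_v(\omega,\tau):\tau_I=\tau^0\}&\text{if }\omega_I=\omega^0,\\-\infty&\text{otherwise.}\end{cases}$$
For $p\in[m_1]^n$, put $t_{v,y,\alpha}(p)=b'_v(\beta_p(y))$. The number of these pairs of functions is at most
$$2^n\cdot|Y_0|^n\cdot2^n|X_1|^{\varepsilon'n}=(8|Y_0|)^n.$$

Theorem 9 gives $Z\subseteq\Omega^n$ and $p\in[m_1]^n$ such that $Z[p]=X_0^n$ and all the projected sets are $\varepsilon n$-narrow. For $x\in X_0^n$, put
$$\operatorname{Lift}(x)=\{(\omega,\tau):\omega\in Z,\ \omega[p]=x,\ \text{and }(\omega_i,\tau_i)\text{ is }p_i\text{-suitable for all }i\}.$$
These sets are nonempty. By (6), Lemma 5 with the map $\beta_p$ gives a protocol $(a''_v,b''_v)$ for $F_H\circ\mathcal G_0$.

**Step 3: this protocol is narrow.** Fix $v$ and $y$, and put $t=b''_v(y)=b'_v(\beta_p(y))$. Suppose $a''_v(x)>t$. Choose $(\omega,\tau)\in\operatorname{Lift}(x)$ with $a'_v(\omega,\tau)>t$.

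By (8), there is a set $I$ of size at most $\varepsilon'n$ such that $f_{v,y,\alpha}(\omega)>t$ for $\alpha=(\omega_I,\tau_I)$. Hence $x$ belongs to the $\varepsilon n$-narrow set
$$A=\{\omega'\in Z:f_{v,y,\alpha}(\omega')>t\}[p].$$
It suffices to show that $a''_v>t$ on all of $A$.

Let $x'=\omega'[p]$, where $\omega'\in Z$ and $f_{v,y,\alpha}(\omega')>t$. Then $\omega'_I=\omega_I$. Put $\tau'_i=\tau_i$ for $i\in I$. For $i\notin I$, choose $\tau'_i$ so that $(\omega'_i,\tau'_i)$ is $p_i$-suitable. Then $(\omega',\tau')\in\operatorname{Lift}(x')$, and
$$a''_v(x')\ge a'_v(\omega',\tau')\ge f_{v,y,\alpha}(\omega')>t.$$

So every column is a union of $\varepsilon n$-narrow sets, and is therefore $\varepsilon n$-narrow. This contradicts (5), proving Proposition 12 and Theorem 1. ∎

## 6. A hard monotone function with linear-size circuits

**Proof of Theorem 2.** The proof of Theorem 1 applies to every function that accepts all $M_x$ and rejects all $G_y$. We construct a simple monotone function with this property, on $N=|E|$ variables.

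Let $s\in\{\pm1\}^V$ equal $+1$ on one side $V_1$ of $\Gamma$ and $-1$ on the other side $V_2$. For a spanning subgraph $G$ with Laplacian $\mathcal L_G$, and a positive integer $B$, put
$$\mathcal E(G)=s^{\mathsf T}(I+B\mathcal L_G)^{-1}s.$$
Adding an edge increases $\mathcal L_G$ in the positive semidefinite order, so it cannot increase $\mathcal E$.

If $G$ is a perfect matching, then $\mathcal L_Gs=2s$, and so $\mathcal E(G)=|V|/(1+2B)$.

If $G=G_y$, the set $S=(V_1\setminus C_y)\cup(V_2\cap C_y)$ is a union of connected components. Thus $\mathcal L_G\mathbf 1_S=0$. Also $\sum_{v\in S}s_v=|V|/2-|C_y|=\gamma|V|$. Projecting $s$ onto the eigenvector $\mathbf 1_S$ gives
$$\mathcal E(G_y)\ge\frac{(\gamma|V|)^2}{|S|}\ge\gamma^2|V|.$$
Fix $B$ with $1/(1+2B)<\gamma^2/4$.

We now approximate $\mathcal E$ by a polynomial. The matrix $W_G=I-\mathcal L_G/\Delta$ is symmetric and stochastic. With $a=B\Delta/(1+B\Delta)$,
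$$\mathcal E(G)=(1-a)\sum_{j\ge0}a^j\,s^{\mathsf T}W_G^js.$$
We have $\|W_G^js\|_\infty\le1$. Adding an edge changes $W_G$ by a matrix whose entries have total absolute value $4/\Delta\le4$. By telescoping, it changes $s^{\mathsf T}W_G^js$ by at most $4j$.

Let $\mathcal E_J$ be the sum truncated after $j=J$, and put $\eta=4\sum_{j>J}ja^j$. The tail $\mathcal E-\mathcal E_J$ has absolute value at most $\eta|V|$, and it changes by at most $\eta$ when an edge is added. Therefore
$$\Phi(G)=\eta\,|E(G)|-\mathcal E_J(G)$$
is nondecreasing in $G$, and $|\Phi+\mathcal E|\le\eta(\Delta+1)|V|$.

Choose the constant $J$ so that $\eta(\Delta+1)<\gamma^2/4$, and define
$$f(G)=1\quad\Longleftrightarrow\quad\Phi(G)\ge-\gamma^2|V|/2.$$
Then $f$ is monotone, accepts every $M_x$, and rejects every $G_y$. So it requires monotone real circuits of size $2^{\Omega(N)}$.

For $j\le J$, each entry of $W_G^js$ is a polynomial of degree at most $J$ in a bounded number of nearby edge variables. After clearing a constant denominator, $\Phi$ is an integer polynomial of degree at most $J$ with $O(N)$ monomials and bounded nonconstant coefficients. Carry-save addition evaluates it and compares it with the threshold in size $O(N)$ and depth $O(\log N)$. Dummy variables give all large input lengths. ∎
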